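\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22truemm]{geometry}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{remark}[dfn]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ed}{\mathbb{E}}
\newcommand{\KK}{\mathbf{KK}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Br}{\operatorname{Bar}}
\DeclareMathOperator*{\colim}{colim}

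\title{Asymptotically abelian actions on Kirchberg algebras\\ and $\Ed_d$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a unital Kirchberg algebra admits an asymptotically abelian action of $\Z^d$ by KK-trivial automorphisms if and only if it is an $\Ed_d$-algebra in KK-theory. The proof realizes every nuclear $\Ed_d$-algebra by a translation covariant net of C*-algebras on the lattice. We also prove a version for cocycle perturbations of a given outer action. As an application, we determine which unital UCT Kirchberg algebras with finitely generated K-theory have an asymptotically abelian automorphism. All Cuntz algebras do.
\end{abstract}

\section{Introduction}
An action $\gamma$ of $G=\Z^d$ on a unital C*-algebra $A$ is called \emph{asymptotically abelian} if
\[\lim_{g\to\infty}\|\gamma_g(a)b-b\gamma_g(a)\|=0,\qquad a,b\in A.\]
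The notion goes back to Doplicher--Kastler--Robinson \cite{DKR} and Ruelle \cite{Ru}, who abstracted it from the translations of a quantum system. It is the classical source of ergodic actions. An element fixed by some $\gamma_g$, $g\neq0$, is central, so for simple $A$ every such $\gamma_g$ is ergodic. The standard examples are the shifts on infinite tensor products. These exist only when $A\cong A\otimes A$, which already excludes the Cuntz algebras $\cO_n$ for $3\leq n<\infty$.

K. Matsumoto and T. Sogabe \cite{MS} showed that ergodicity itself meets no K-theoretic obstruction. Every countably infinite group acts ergodically on every unital Kirchberg algebra, and every outer action of an infinite amenable group on such an algebra has an ergodic cocycle perturbation. Their method is to encode the K-theory in an extension, apply the Pimsner construction, and pass to a corner. Its generators are free, so the resulting actions are far from asymptotically abelian.

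In this paper we identify the obstruction to asymptotic abelianness and show that it is the only one. Kasparov's category is the homotopy category of a symmetric monoidal $\infty$-category $\KK$. Thus one can ask whether $A$ is an algebra in $\KK$ over the little $d$-cubes operad $\Ed_d$, with unit $KK(1_A)$. If so, we call $A$ an \emph{$\Ed_d$-algebra}. For $d=1$ this means that there is a coherently associative product in $KK(A\otimes A,A)$, and larger $d$ imposes more and more commutativity.

\begin{thm}\label{main}
Let $A$ be a unital Kirchberg algebra, and let $G=\Z^d$ with $d\geq1$. The following are equivalent.
\begin{enumerate}
\item There is an asymptotically abelian action $\gamma$ of $G$ on $A$ with $KK(\gamma_g)=KK(\id_A)$ for all $g\in G$.
\item $A$ is an $\Ed_d$-algebra.
\end{enumerate}
In this case $\gamma$ can be chosen to be local and to satisfy $(A,\gamma)\sim_{KK^G}(A,\id)$.
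\end{thm}

Here \emph{local} means that $A$ is the quasi-local algebra of a net on $\Z^d$ and that $\gamma$ is the translation action (see Sec.~\ref{notation}). The UCT is not assumed. For finitely generated K-theory the condition on $KK(\gamma_g)$ can be dropped, and for $d=1$ the answer is elementary.

\begin{thm}\label{fg}
Let $A$ be a unital Kirchberg algebra that satisfies the UCT and has finitely generated K-groups.
\begin{enumerate}
\item $A$ admits an asymptotically abelian action of $\Z^d$ if and only if it is an $\Ed_d$-algebra.
\item $A$ admits an asymptotically abelian automorphism if and only if one of the following holds:
\begin{itemize}
\item[(a)] $[1_A]_0$ generates an infinite cyclic direct summand of $K_0(A)$;
\item[(b)] $[1_A]_0$ has finite order $n$, and $nK_0(A)=nK_1(A)=0$.
\end{itemize}
\end{enumerate}
In case (a), there are asymptotically abelian actions of $\Z^d$ for all $d$.
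\end{thm}

\begin{remark}
Multiplicative structures on Cuntz algebras in $\KK$ are discussed by Bunke--Land--Pennig \cite[5.11--5.13]{BLP}. They observe that $\cO_{n+1}$ is always an $\Ed_1$-algebra. They also observe that $\cO_{p+1}$, $p$ prime, is not an $\Ed_2$-algebra, by the Hopkins--Mahowald theorem, and that $\cO_{p^{d+1}+1}$ is an $\Ed_d$-algebra for odd $p$, by Burklund's theorem \cite{Bur}. Our results turn these facts into dynamics. For example, $\cO_3$ has an asymptotically abelian action of $\Z$ but none of $\Z^2$.
\end{remark}

Next we prescribe the action up to cocycle conjugacy. An action $\alpha$ on $A$ defines a functor $BG\to\KK$. We say that $(A,\alpha)$ is an $\Ed_d$-algebra if this functor lifts to $\Alg_{\Ed_d}(\KK)$, again with unit $KK(1_A)$.

\begin{thm}\label{cocycle}
Let $\alpha$ be a pointwise outer action of $G=\Z^d$ on a unital Kirchberg algebra $A$. If $(A,\alpha)$ is an $\Ed_d$-algebra, then $\alpha$ has a cocycle perturbation that is local, and hence asymptotically abelian.

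Conversely, suppose that the group $\{KK(\alpha_g)\mid g\in G\}$ is finite. If $\alpha$ has an asymptotically abelian cocycle perturbation, then $(A,\alpha)$ is an $\Ed_d$-algebra.
\end{thm}

The finiteness assumption is automatic for UCT algebras with finite K-groups. For a single automorphism we obtain the following.

\begin{cor}\label{cuntz}
For $2\leq n\leq\infty$ and every aperiodic automorphism $\alpha$ of $\cO_n$, there is a unitary $u\in\cO_n$ such that $\Ad u\circ\alpha$ is asymptotically abelian.
\end{cor}

\begin{remark}
The obstruction depends on the action and not only on the algebra. Let $A$ satisfy the UCT, with $K_1(A)=0$ and with $K_0(A)=(\Z/3)^2$ having the basis $[1_A]_0,x$. By Theorem \ref{fg}, $A$ has an asymptotically abelian automorphism. However, $x\mapsto x+[1_A]_0$ preserves no ring structure with unit $[1_A]_0$, since no monic quadratic polynomial over $\Z/3$ is invariant under $x\mapsto x+1$. So an aperiodic automorphism inducing this map has an ergodic inner perturbation by \cite{MS}, but no asymptotically abelian one.
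\end{remark}

\begin{remark}
An asymptotically abelian action of $\R^d$ restricts to an action as in Theorem \ref{main}, so it also forces $A$ to be an $\Ed_d$-algebra. We do not prove the converse for $\R^d$, since our construction uses the lattice.
\end{remark}

\section{Preliminaries}
\subsection{Notation}\label{notation}
Throughout, $G=\Z^d$. Tensor products of C*-algebras are maximal ones. For sets of operators $X,Y$, we write $[XY]$ for the closed linear span of the products.

A \emph{box} is a nonempty finite product of intervals in $\Z^d$. An action $\gamma$ on a unital C*-algebra $A$ is \emph{local} if there are unital C*-subalgebras $A(s)$, indexed by the boxes, with the following properties. They increase with $s$ and have dense union, $\gamma_g(A(s))=A(s+g)$, and $A(s)$ commutes with $A(t)$ whenever $s\cap t=\emptyset$. Local actions are asymptotically abelian.

An asymptotically abelian action on a simple unital C*-algebra $A\neq\C$ is pointwise outer. Indeed, if $\gamma_g=\Ad u$ with $g\neq0$, then $u$ is fixed by $\gamma_g$ and hence central. So $\gamma_g=\id$, which makes $A$ commutative.

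\subsection{KK-theory and $\Ed_d$-algebras}
We refer to \cite{LN,BEL,Bu} for the stable symmetric monoidal $\infty$-category $\KK$ of separable C*-algebras. A C*-algebra and its image in $\KK$ are denoted by the same letter. The passage to $\KK$ is symmetric monoidal. It takes semisplit extensions to cofibre sequences, countable $c_0$-sums to coproducts, and inclusions of full corners to equivalences. If $A_1\subset A_2\subset\cdots$ are separable and nuclear and all inclusions are KK-equivalences, then so is $A_1\subset\overline{\bigcup_n A_n}$, by the Milnor sequence \cite{RS}.

We also use the E-theory analogue $\EE$ from \cite{Bu}. There is a symmetric monoidal functor from all C*-algebras to $\Ind(\EE)$ that is homotopy invariant and takes every extension to a cofibre sequence. The comparison functor $\KK\to\EE$ is symmetric monoidal, and it is fully faithful on nuclear C*-algebras \cite{CH}.

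\begin{lem}\label{borel}
For $G=\Z^d$, the functor $KK^G\to\Fun(BG,\KK)$ is fully faithful.
\end{lem}
\begin{proof}
Fix $B$, and consider the $G$-algebras $A$ for which $KK^G_*(A,B)\to\pi_*\Map(A,B)$ is bijective. This class is closed under $KK^G$-equivalences, suspensions and equivariantly semisplit extensions. It contains each induced algebra $C_0(G,D)$, because restriction to the summand at $0$ identifies both sides with $KK_*(D,B)$ (cf.\ \cite{MN}). By the cubical cell structure of $\R^d$, it contains $C_0(\R^d)\otimes A$ for every $A$. Finally, $C_0(\R^d)$ with the translation action is $KK^G$-equivalent to $C_0(\R^d)$ with the trivial action \cite{Kas}.
\end{proof}

For operads we follow \cite{HA}. Let $\mathrm{Disc}$ be the coloured operad whose colours are the open Euclidean balls in $\R^d$ of radius greater than $1$. It has one operation $(U_1,\dots,U_k)\to U$ if the $U_i$ are disjoint subsets of $U$, and none otherwise. A $\mathrm{Disc}$-algebra is \emph{locally constant} if all unary operations act by equivalences. We use the following variant of a theorem of Lurie.

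\begin{thm}[{\cite[Theorem 2.3]{CC}}]\label{disc}
In any symmetric monoidal $\infty$-category, restriction along $\mathrm{Disc}\to\Ed_d$ is an equivalence from $\Ed_d$-algebras to locally constant $\mathrm{Disc}$-algebras.
\end{thm}

\subsection{Kirchberg algebras}
\begin{thm}[{Kirchberg--Phillips \cite{Ph}, Gabe--Szab\'o \cite[Theorem 6.2]{GS}}]\label{class}
Let $A,B$ be unital Kirchberg algebras. If there is a KK-equivalence taking $[1_B]_0$ to $[1_A]_0$, then $A\cong B$. If $\alpha,\gamma$ are pointwise outer actions of $G$ on $A,B$ and there is a $KK^G$-equivalence taking $[1_B]_0$ to $[1_A]_0$, then $\gamma$ is conjugate to a cocycle perturbation of $\alpha$.
\end{thm}

\subsection{Extensions and Toeplitz algebras}
The next lemma is a form of the device used in \cite{MS} to turn a KK-class into the inclusion of an ideal. We write $\K=\K(\C\oplus\ell^2)$, and $e_0$ for the projection onto $\C$.

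\begin{lem}\label{ext}
Let $A$ and $B\neq0$ be separable and nuclear, and let $\xi\in KK(B,A)$. There are a separable nuclear C*-algebra $E$ with
\[B\otimes\K\subset E\subset\mathcal{M}(B\otimes\K),\qquad (1\otimes e_0)E\subset B\otimes\K,\]
and a KK-equivalence from $E$ to $A$ whose restriction to $B=B\otimes e_0$ is $\xi$.
\end{lem}
\begin{proof}
Represent $\xi$ by an extension of $B$ by $SA\otimes\K$. Its middle term is nuclear and represents the fibre of $\xi$. So there is an exact triangle $SC\to B\xrightarrow{\xi}A\to C$ with $C$ separable and nuclear. The first arrow is the connecting map of an essential extension $E_0$ of $C$ by $B\otimes\K(\ell^2)$ (see \cite[Sec.~15, 17, 19]{Bl}). Comparing the two triangles gives a KK-equivalence from $E_0$ to $A$ that restricts to $\xi$. Put $E=E_0+B\otimes\K$, which contains $E_0$ as a full corner.
\end{proof}

\begin{thm}\label{toep}
Let $D\subset\B(H)$ be a separable nuclear C*-algebra. Let $X\subset\B(H)$ be a separable closed subspace with $[DX]=X=[XD]$ and $X^*X\subset D$. Suppose that $D$ acts faithfully on $(XH)^\perp$. Then $C^*(D,X)$ is nuclear, and $D\subset C^*(D,X)$ is a KK-equivalence.
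\end{thm}

Indeed, $C^*(D,X)$ is the Toeplitz algebra of the correspondence $X$ by \cite[Theorem 2.1]{FR}, and it is nuclear by \cite[Theorem 7.2]{Kat}. The KK-equivalence is Pimsner's \cite[Theorem 4.4]{P}; see \cite{PSST} for general nondegenerate correspondences.

\section{Idea of Construction}
This section is only an outline. Place a copy of $A$ at each point of $\Z^d$ and take the tensor product. The shift is local, but the K-theory is too large, as a box with $k$ points carries $A^{\otimes k}$ instead of $A$. We correct this one box at a time.

Suppose that algebras equivalent to $A$ have been assigned to all proper sub-boxes of $s$. Together they generate an algebra that represents a finite homotopy colimit of tensor powers of $A$. An $\Ed_d$-structure provides a coherent map from this colimit to $A$, and Lemma \ref{ext} turns the map into an inclusion. Its target is the algebra assigned to $s$.

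The union $E$ of these algebras is KK-equivalent to $A$. As in \cite{MS}, the unit is represented by a minimal projection $e$, so $eEe=\C$, and a Pimsner construction is needed to make $e$ full. In place of the free generators of \cite{Ku,MS}, we use generators indexed by boxes, which commute when the boxes are disjoint. They can be adjoined one box at a time, and each step is a Toeplitz algebra. The corner at $e$ is then a Kirchberg algebra with a local action.

In the other direction, we view an asymptotically abelian system from a great distance. The observables located in $tU$, as $t\to\infty$, form an algebra attached to the ball $U$, and disjoint balls give commuting algebras. This is a prefactorization algebra in the sense of \cite{CG}, to which Theorem \ref{disc} applies.

\section{Construction of local actions}
This section proves the following realization theorem.

\begin{thm}\label{real}
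Let $(A,\alpha)$ be a unital separable nuclear $G$-algebra that is an $\Ed_d$-algebra. Then there are a unital Kirchberg algebra $B$, a local action $\gamma$ on $B$, and a $KK^G$-equivalence from $(B,\gamma)$ to $(A,\alpha)$ taking $[1_B]_0$ to $[1_A]_0$.
\end{thm}

\subsection{Systems of extensions}
A \emph{configuration} is a finite, possibly empty, set of pairwise disjoint boxes. We identify a box $s$ with $\{s\}$. Write $T\leq S$ if every member of $T$ lies in a member of $S$. The meet $S\wedge T$ exists and consists of the nonempty intersections $s\cap t$ with $s\in S$, $t\in T$. A \emph{lower set} is a nonempty downward closed set of configurations. A configuration also stands for the finite lower set it generates.

Suppose that a separable Hilbert space $H_s$ is given for each box, with $H_{s+g}=H_s$. Put
\[H_S=\bigotimes_{s\in S}H_s,\qquad H_\emptyset=\C\Omega,\qquad \cH=\bigoplus_SH_S,\qquad \cH(\Lambda)=\bigoplus_{S\in\Lambda}H_S\]
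for a lower set $\Lambda$. Let $P_\Lambda$ be the projection onto $\cH(\Lambda)$. Operators on $\cH(\Lambda)$ are extended by zero to $\cH$. Note that $P_SP_T=P_{S\wedge T}$ and $\cH(S)=\bigotimes_{s\in S}\cH(s)$.

\begin{dfn}
A \emph{system} consists of such spaces $H_s$ and of separable nuclear C*-algebras $\K(\cH(s))\subset E(s)\subset\B(\cH(s))$, such that translation by $g$ carries $E(s)$ onto $E(s+g)$, and
\begin{equation}\label{sys}
E(T)\subset E(s),\qquad P_TE(s)P_U\subset[E(T)E(U)]\qquad\text{for all }T,U\leq s.
\end{equation}
Here $E(S)=\bigotimes_{s\in S}E(s)\subset\B(\cH(S))$, and $E(\emptyset)=\C e$ for the projection $e$ onto $\C\Omega$.
\end{dfn}

We also allow systems defined only on a $G$-invariant family of boxes that is closed under taking sub-boxes. For a lower set $\Lambda$, let $E(\Lambda)$ be the C*-algebra generated by the $E(S)$ with $S\in\Lambda$. It contains $\K(\cH(\Lambda))$.

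\begin{lem}\label{corner}
For lower sets $\Lambda',\Lambda''\subset\Lambda$, we have
\[[P_{\Lambda'}E(\Lambda)P_{\Lambda''}]=[E(\Lambda')E(\Lambda'')]=[E(\Lambda')E(\Lambda'\cap\Lambda'')E(\Lambda'')].\]
In particular, $P_{\Lambda'}$ is a multiplier of $E(\Lambda)$ with corner $E(\Lambda')$.
\end{lem}
\begin{proof}
Taking tensor products, we see that \eqref{sys} holds with a configuration $S$ in place of $s$. Hence, for all configurations $R,S,T$,
\begin{gather*}
P_RE(S)=P_{R\wedge S}E(S)\subset[E(R\wedge S)E(S)],\\
E(R)E(S)E(T)=E(R)P_{R\wedge S}E(S)P_{S\wedge T}E(T)\subset[E(R)E(T)].
\end{gather*}
By the second formula, $E(\Lambda)$ is the closed span of the products $E(S)E(T)$ with $S,T\in\Lambda$. By inclusion--exclusion, $P_{\Lambda'}P_S$ is an integer combination of projections $P_R$ with $R\in\Lambda'$ and $R\leq S$. The two formulas now show that $P_{\Lambda'}E(\Lambda)P_{\Lambda''}$ lies in the closed span of the products $E(R)E(T)$ with $R\in\Lambda'$, $T\in\Lambda''$. The first formula also gives $E(R)E(T)\subset[E(R)E(R\wedge T)E(T)]$. The reverse inclusions are clear.
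\end{proof}

\begin{lem}\label{colim}
If $\Lambda$ is finite, then $E(\Lambda)$ is nuclear, and $\colim_{S\in\Lambda}E(S)\to E(\Lambda)$ is an equivalence in $\KK$.
\end{lem}
\begin{proof}
We use induction on $|\Lambda|$. The claim is clear if $\Lambda$ has a greatest element. Otherwise $\Lambda=\Lambda'\cup\Lambda''$ for two smaller lower sets. Let $I',I'',I$ be the ideals of $E(\Lambda)$ generated by $E(\Lambda')$, $E(\Lambda'')$, $E(\Lambda'\cap\Lambda'')$. They contain these algebras as full corners, so they are nuclear. We have $I'+I''=E(\Lambda)$, and $I'\cap I''=[I'I'']=I$ by Lemma \ref{corner}. Thus $E(\Lambda)$ is nuclear and $E(\Lambda)/I''\cong I'/I$. It follows that $E(\Lambda)$ is the pushout in $\KK$ of
\[E(\Lambda')\leftarrow E(\Lambda'\cap\Lambda'')\to E(\Lambda'').\]
The colimit over $\Lambda$ decomposes in the same way, because the nerve of $\Lambda$ is the union of the nerves of $\Lambda'$ and $\Lambda''$.
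\end{proof}

\subsection{Finding the extensions}
List the boxes up to translation as $c_1,c_2,\dots$, in order of non-decreasing cardinality. Let $\cP$ be the operad with these colours in which an operation $(c_{i_1},\dots,c_{i_k})\to c_n$, $k\geq0$, is a tuple $(g_1,\dots,g_k)\in G^k$ such that the boxes $c_{i_j}+g_j$ are disjoint subsets of $c_n$. Composition adds the translations. Every operation other than an identity has $i_j<n$ for all $j$. Let $\cP_n$ be the full suboperad on $c_1,\dots,c_n$.

A system defines a $\cP$-algebra $c\mapsto E(c)$ in C*-algebras. Its operations are the non-unital inclusions $E(S)\subset E(c)$.

For a $\cP_{n-1}$-algebra $X$ in $\KK$, put
\[LX=\colim_{S<c_n}\ \bigotimes_{s\in S}X(s),\]
where $X(s)$ is the value of $X$ on the colour of $s$.

\begin{lem}\label{latch}
The $\infty$-category $\Alg_{\cP_n}(\KK)$ is equivalent to the $\infty$-category of pairs consisting of a $\cP_{n-1}$-algebra $X$ and a morphism $LX\to Y$ in $\KK$. Under this equivalence, $Y$ is the value at $c_n$.
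\end{lem}
\begin{proof}
Since $\KK$ is closed in $\Ind(\KK)$ under tensor products and finite colimits, it suffices to prove this for $\Ind(\KK)$. There, restriction to $\cP_{n-1}$ has a left adjoint, the operadic left Kan extension \cite[3.1.3.5]{HA}. It does not change the old colours. Its value at $c_n$ is $LX$, because the category of active maps from $\cP_{n-1}$ to $c_n$ is equivalent to the poset $\{S<c_n\}$. The counit gives a functor from $\cP_n$-algebras to pairs.

On both sides, evaluation at the $n$ colours is conservative and preserves limits and sifted colimits, so it is monadic. Only the identity of $c_n$ has $c_n$ as an input. Therefore, on both sides, the free object on $(Y_1,\dots,Y_n)$ consists of the free $\cP_{n-1}$-algebra $X$ on $(Y_1,\dots,Y_{n-1})$ and the map $LX\to LX\oplus Y_n$. The functor is an equivalence by \cite[4.7.3.16]{HA}.
\end{proof}

\begin{lem}\label{rect}
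Let $F$ be a $\cP$-algebra in $\KK$ whose values are represented by nuclear C*-algebras. Then $F$ is equivalent to the $\cP$-algebra defined by a system.
\end{lem}
\begin{proof}
Suppose that a system has been defined on the translates of $c_1,\dots,c_{n-1}$, together with an equivalence to $F$ over $\cP_{n-1}$. Put $s=c_n$ and $\Lambda=\{S<s\}$. For $n=1$ we have $\Lambda=\{\emptyset\}$ and $E(\Lambda)=\C$. Lemma \ref{colim} gives a morphism
\[\xi:E(\Lambda)\simeq LE\simeq LF\to F(s).\]
Apply Lemma \ref{ext} to $\xi$, and call the resulting algebra $E(s)$. Put $H_s=\cH(\Lambda)\otimes\ell^2$. Then $\cH(s)=\cH(\Lambda)\otimes(\C\oplus\ell^2)$ and $P_\Lambda=1\otimes e_0$. Since $E(\Lambda)$ contains $\K(\cH(\Lambda))$, we get $\K(\cH(s))\subset E(s)\subset\B(\cH(s))$. Define $E(s+g)$ by translation.

We check \eqref{sys}. For $T,U<s$ it follows from $P_\Lambda E(s)P_\Lambda=E(\Lambda)$ and Lemma \ref{corner}. For $T<s$ and $U=s$, we have
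\[P_TE(s)=(P_T\otimes e_0)(E(\Lambda)\otimes\K)\subset[E(T)E(s)].\]
The case $T=s$, $U<s$ follows by taking adjoints, and the case $T=U=s$ is trivial.

By construction, $LE\to E(s)$ is equivalent to $LF\to F(s)$. By Lemma \ref{latch}, the given equivalence extends to $\cP_n$. Since $\Alg_\cP(\KK)=\lim_n\Alg_{\cP_n}(\KK)$, this completes the proof.
\end{proof}

For a system, let $E$ be the closure of $\bigcup_sE(s)$. It is separable and nuclear, and $G$ acts on it by translation.

\begin{cor}\label{nonunital}
In the situation of Theorem \ref{real}, there are a system and a $KK^G$-equivalence from $E$ to $(A,\alpha)$ taking $[e]_0$ to $[1_A]_0$.
\end{cor}
\begin{proof}
An $\Ed_d$-algebra with a $G$-action is an algebra over the operad with spaces of operations $\Ed_d(k)\times G^k$, by \cite[2.4.3.18]{HA}. Thicken each box $c$ to $c+[0,1]^d$ and rescale it to the unit cube. Every operation of $\cP$ then gives a configuration of little cubes, as well as a tuple in $G^k$. This is a map of operads. Pulling back $(A,\alpha)$ along it gives a $\cP$-algebra $F$. All values of $F$ are $A$, all unary operations are equivalences, and the nullary operations are $KK(1_A)$. Choose a system for $F$ by Lemma \ref{rect}.

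All inclusions $E(s)\subset E(t)$ are KK-equivalences, and hence so are the inclusions $E(s)\subset E$. Let $\mathcal{C}$ be the category of unary operations of $\cP$, and let $p:\mathcal{C}\to BG$ record the translation. We obtain equivalences
\[p^*E\simeq E(-)|_{\mathcal{C}}\simeq F|_{\mathcal{C}}\simeq p^*(A,\alpha)\]
in $\Fun(\mathcal{C},\KK)$, which take $[e]_0$ to $[1_A]_0$. The category $\mathcal{C}$ is the quotient of the directed poset of boxes by the free action of $G$. So $p$ is a weak homotopy equivalence, and $p^*$ is fully faithful. Thus $E\simeq(A,\alpha)$ in $\Fun(BG,\KK)$, and Lemma \ref{borel} applies.
\end{proof}

\subsection{A local Pimsner construction}
Fix a system, and fix orthonormal bases $(\xi_{s,i})_{i\geq1}$ of the spaces $\cH(s)$ that are compatible with translations. Let $W$ be the monoid generated by the pairs $(s,i)$, subject to the relations that $(s,i)$ and $(t,j)$ commute when $s\cap t=\emptyset$. This is a right-angled Artin monoid (see \cite{CL}). Let $T_w$, $w\in W$, be its left regular representation on $\cF=\ell^2(W)$. The isometries $T_{s,i}$ satisfy
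\begin{equation}\label{rel}
T_{s,i}^*T_{t,j}=\begin{cases}T_{t,j}T_{s,i}^*&\text{if }s\cap t=\emptyset,\\ \delta_{s,t}\delta_{i,j}1&\text{if }s\cap t\neq\emptyset.\end{cases}
\end{equation}

For a set $J$ of boxes, let $W_J$ be the submonoid generated by the $(t,i)$ with $t\in J$. Let $N_J$ be the von Neumann algebra generated by the corresponding isometries. It is the weakly closed span of the operators $T_wT_{w'}^*$ with $w,w'\in W_J$.

The restriction of $N_J$ to $\ell^2(W_J)$ is faithful. To see this, let $K$ be the common kernel of the $T_{t,i}^*$ with $t\in J$. By \eqref{rel} and induction on word length, $\delta_w\otimes\zeta\mapsto T_w\zeta$ is a unitary from $\ell^2(W_J)\otimes K$ onto $\cF$. Under this unitary, $N_J$ acts on the first factor only.

For a box $s$, let $s^\perp$ be the lower set of configurations all of whose members are disjoint from $s$. Let $s^+=\{S\sqcup S'\mid S\leq s,\ S'\in s^\perp\}$. Then
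\[\cH(s^+)=\cH(s)\otimes\cH(s^\perp),\qquad E(s^+)=E(s)\otimes E(s^\perp).\]
Write $Q_s=P_{s^\perp}$ and $R_s=P_{s^+}$. Define a partial isometry $V_s=Q_sV_sR_s$ on $\cH\otimes\cF$ by
\[V_s\big((\xi_{s,i}\otimes\eta)\otimes\zeta\big)=\eta\otimes T_{s,i}\zeta,\qquad \eta\in\cH(s^\perp),\ \zeta\in\cF.\]
Thus $V_s$ moves the part of a configuration that lies inside $s$ into $\cF$. It belongs to $\B(\cH)\,\bar\otimes\,N_{\{s\}}$.

We regard operators on $\cH$ as operators on $\cH\otimes\cF$. In the following identities, the tensor signs in $1\otimes(\cdot)$ refer to the splitting $\cH(s)\otimes\cH(s^\perp)$.
\begin{itemize}
\item[(V1)] $V_s(1\otimes c)=cV_s$ for $c\in\B(\cH(s^\perp))$.
\item[(V2)] If $s\cap t=\emptyset$, then $V_t$ commutes with $Q_s$, and $V_tR_s=1\otimes V_tQ_s$.
\item[(V3)] If all boxes in $J$ are disjoint from $s$, then $V_s^*xV_s=1\otimes Q_sxQ_s$ for $x\in\B(\cH)\,\bar\otimes\,N_J$.
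\item[(V4)] If $s,t\notin J$ are distinct and $s\cap t\neq\emptyset$, then $V_s^*xV_t=0$ for $x\in\B(\cH)\,\bar\otimes\,N_J$.
\end{itemize}
The first two follow from the definition. For (V3), note that $T_{s,i}$ commutes with $N_J$. For (V4), note that \eqref{rel} gives $T_{s,i}^*T_wT_{w'}^*T_{t,j}=0$ for $w,w'\in W_J$.

Now define
\[D_J=C^*(E,\ V_tE\mid t\in J)\subset\B(\cH)\,\bar\otimes\,N_J.\]
By Lemma \ref{corner} and (V1),
\[V_tE\subset[V_t(E(t)\otimes E(t^\perp))E]\subset[EV_tE].\]
Therefore $D_J=[ED_J]=[D_JE]$. The next lemma is the main point of the construction.

\begin{lem}\label{key}
If $J$ is finite and $s\notin J$, then $V_s^*D_JV_sE\subset D_J$.
\end{lem}
\begin{proof}
We use induction on $|J|$.

\emph{Case 1: some $t\in J$ meets $s$.} Put $J'=J\setminus\{t\}$ and $X=[D_{J'}V_tD_{J'}]$. The induction hypothesis for $(J',t)$ gives $X^*X\subset D_{J'}$. Hence $D_J=C^*(D_{J'},X)$ is the closed span of $D_{J'}$, $XD_J$ and $D_JX^*$. By (V4) we have $V_s^*X=0$. So $V_s^*D_JV_s\subset[V_s^*D_{J'}V_s]$, and the induction hypothesis for $(J',s)$ gives the claim.

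\emph{Case 2: all boxes in $J$ are disjoint from $s$.} This includes the case $J=\emptyset$. Put
\[E'=E(s^\perp),\qquad D'=C^*(E',\ V_tE'\mid t\in J),\qquad Y=[ED'].\]
By (V2), $D'=Q_sD'Q_s$. We claim that $D_JY\subset Y$. Since $Y=[EQ_sD']$, it suffices to show that $V_tEQ_s$ and $EV_t^*EQ_s$ lie in $Y$ for $t\in J$.

Fix $t\in J$ and put $\Lambda=t^\perp\cap s^\perp$. We have $E(t^+\cap s^\perp)=E(t)\otimes E(\Lambda)\subset E'$. Lemma \ref{corner} gives
\[R_tEQ_s\subset\big[\big(E(t)\otimes[E(t^\perp)E(\Lambda)]\big)E'\big],\qquad Q_tEQ_s\subset[E(t^\perp)E(\Lambda)E'].\]
The first inclusion and (V1) show that
\[V_tEQ_s\subset[E(t^\perp)V_t(E(t)\otimes E(\Lambda))E']\subset[EV_tE']\subset Y.\]
By the second inclusion, $EV_t^*EQ_s$ lies in the closed span of the elements
\[aV_t^*ca'=a(1_{\cH(t)}\otimes c)V_t^*a',\qquad a\in E,\quad c\in[E(t^\perp)E(\Lambda)],\quad a'\in E'.\]
The operator $a(1\otimes c)$ belongs to $E$, because $aR_t\in[E(E(t)\otimes E(t^\perp))]$. It vanishes on the orthogonal complement of $\cH(t)\otimes\cH(\Lambda)\subset\cH(s^\perp)$. So it lies in $EQ_s\subset[EE']$. It follows that $aV_t^*ca'\in[EE'V_t^*E']\subset Y$, which proves the claim.

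Since $EQ_s\subset Y$ and $D_J=[D_JE]$, the claim gives $D_JQ_s\subset Y$. Hence
\[Q_sD_JQ_s\subset[Q_sEQ_sD']\subset D'.\]
Next, $E(s)\otimes D'\subset D_J$. Indeed, $E(s)\otimes E'\subset E$, and (V2) gives $b\otimes V_ta'=V_t(b\otimes a')$ for $b\in E(s)$ and $a'\in E'$. Finally, for $x\in D_J$, (V3) and Lemma \ref{corner} yield
\[V_s^*xV_sE=(1\otimes Q_sxQ_s)R_sE\subset[(1\otimes D')(E(s)\otimes E')E]\subset D_J.\qedhere\]
\end{proof}

Let $D$ be the closure of the union of the $D_J$ over all finite $J$.

\begin{lem}\label{kkeq}
The algebra $D$ is separable and nuclear, the inclusion $E\subset D$ is a KK-equivalence, and $e$ is full in $D$.
\end{lem}
\begin{proof}
Let $J$ be finite and $s\notin J$, and put $X=[D_JV_sD_J]$. We have $D_{J\cup\{s\}}=C^*(D_J,X)$, and $X^*X\subset D_J$ by Lemma \ref{key}. The ranges of the elements of $X$ lie in the closed span of the spaces $\cH\otimes\delta_w$ for which $w$ contains a letter $(s,i)$. So they are orthogonal to $\cH\otimes\ell^2(W_J)$, on which $D_J$ acts faithfully. Theorem \ref{toep} applies. Adding the boxes one at a time, starting from $D_\emptyset=E$, proves the first two assertions.

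For $a\in E(s)$ we have $V_sa=eV_sa$, so $a^*a=(V_sa)^*e(V_sa)$. Thus the ideal generated by $e$ contains $E$, and it equals $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Take the system from Corollary \ref{nonunital}, and put $B=eDe$. We regard $B$ as a unital subalgebra of $\B(\cF)$. It is separable and nuclear. It contains every $T_{s,i}$, which is obtained by applying $V_s$ to the rank one operator in $E(s)$ that sends $\Omega$ to $\xi_{s,i}$.

Translations act on $\cH$ and $\cF$. They preserve $E$, fix $e$, and carry $V_s$ to $V_{s+g}$. So they define an action on $D$, which restricts to an action $\gamma$ on $B$. The inclusions $E\subset D\supset B$ are equivariant KK-equivalences by Lemma \ref{kkeq}, and hence $KK^G$-equivalences by Lemma \ref{borel}. They identify $e$ with $1_B$. Together with Corollary \ref{nonunital}, this gives the required $KK^G$-equivalence.

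Let $J(s)$ be the set of all sub-boxes of $s$, and put $B(s)=B\cap N_{J(s)}$. These algebras have dense union, because $eD_Je\subset N_J$. They are permuted by $\gamma$, and they commute for disjoint boxes by \eqref{rel}. Thus $\gamma$ is local.

It remains to show that $B$ is simple and purely infinite. If $t\supsetneq s$, then \eqref{rel} gives
\[T_{t,1}^*bT_{t,1}=\langle\delta_1,b\delta_1\rangle1,\qquad b\in N_{J(s)}.\]
Hence $T_{t,1}^*bT_{t,1}\to\langle\delta_1,b\delta_1\rangle1$ in norm for every $b\in B$, as $t$ increases to $\Z^d$. Let $b\in B$ be positive and nonzero. Choose $x$ in the linear span of the $T_w$ with $\langle x\delta_1,bx\delta_1\rangle=1$. For large $t$, the element $T_{t,1}^*x^*bxT_{t,1}$ is invertible. So $y^*by=1$ for some $y\in B$. Since $B\neq\C$, it is simple and purely infinite.
\end{proof}

\section{Construction of $\Ed_d$-structures}
This section proves the converse of Theorem \ref{real}.

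\begin{thm}\label{conv}
Let $\gamma$ be an asymptotically abelian action of $G=\Z^d$ on a unital separable nuclear C*-algebra $A$. If the group $\{KK(\gamma_g)\mid g\in G\}$ is finite, then $(A,\gamma)$ is an $\Ed_d$-algebra.
\end{thm}

We first replace $A$ by a mapping torus, on which $\R^d$ acts, and recover $A$ from it by an Eilenberg--Moore argument.

\subsection{Mapping tori}
For a separable C*-algebra $C$ with an action $\sigma$ of $\Z^d$, put
\[M_C=\{f\in C_b(\R^d,C)\mid f(x+g)=\sigma_g(f(x))\text{ for all }x\in\R^d,\ g\in\Z^d\}.\]
The algebra $Z=C(\R^d/\Z^d)$ acts on $M_C$ by central multipliers.

For any C*-algebra $M$ on which $Z$ acts in this way, let $\Br_r(M)=M\otimes Z^{\otimes r}$ be the simplicial bar construction. Its faces are the action of $Z$ on $M$, the multiplications of adjacent copies of $Z$, and the evaluation of the last copy at $0$. Evaluation at $0$ gives an augmentation $\Br_\bullet(M_C)\to C$. Geometric realizations $|\cdot|$ are taken in $\Ind(\EE)$.

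\begin{lem}\label{bar}
If $A$ is separable and $KK(\sigma_g)=KK(\id_A)$ for all $g$, then $|\Br_\bullet(M_A)|\to A$ is an equivalence.
\end{lem}
\begin{proof}
Let $\Phi(C)$ be the cofibre of $|\Br_\bullet(M_C)|\to C$. The functor $\Phi$ is homotopy invariant and takes equivariant extensions to cofibre sequences. Let $D$ be separable, so that it is compact in $\Ind(\EE)$. Filter the realization by skeleta, and filter each $M_C\otimes Z^{\otimes r}$ by the cells of the tori. This gives an exhaustive filtration of $\pi_*\Map(D,\Phi(C))$, natural in $C$, whose successive quotients are subquotients of the E-theory groups $E_*(D,C)$. Two facts follow.
\begin{itemize}
\item[(i)] If $C$ is contractible as a C*-algebra, then $\Phi(C)=0$.
\item[(ii)] An equivariant automorphism of $C$ that is unipotent on $E_*(D,C)$ is locally unipotent on $\pi_*\Map(D,\Phi(C))$.
\end{itemize}

For $0\leq j\leq d$, let $A_j$ be the mapping torus of $A$ for the first $j$ generators of $\Z^d$, equipped with the pointwise action of $\Z^d$. Thus $A_0=A$ and $A_d=M_A$.

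The action on $A_d$ is the restriction of the translation action $\beta$ of $\R^d$. Let $g\in\Z^d$ act on $C([0,1],A_d)$ by $\beta_{\lambda g}$ at the point $\lambda$. The evaluations at $0$ and $1$ have contractible kernels. By (i), we may therefore compute $\Phi(A_d)$ with the trivial action. For the trivial action $M_C=C\otimes Z$, and the bar construction has an extra degeneracy. Hence $\Phi(A_d)=0$.

Suppose that $\Phi(A_j)=0$ for some $j\geq1$. The algebra $A_j$ is the mapping torus of the $j$-th generator $\tau$ acting on $A_{j-1}$. So there is a fibre sequence
\[\Phi(A_j)\to\Phi(A_{j-1})\xrightarrow{1-\tau}\Phi(A_{j-1}),\]
and $1-\tau$ is invertible. On the other hand, $\tau$ acts trivially on $E_*(D,A)$, and hence unipotently on $E_*(D,A_{j-1})$. By (ii), $1-\tau$ is locally nilpotent on $\pi_*\Map(D,\Phi(A_{j-1}))$. These groups therefore vanish for all $D$, so $\Phi(A_{j-1})=0$. Downward induction gives $\Phi(A)=0$.
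\end{proof}

\subsection{The scaling limit}
The algebras below combine the asymptotic algebra of Connes--Higson \cite{CH} with a support condition in the spirit of Yu's localization algebras \cite{Yu}.

\begin{proof}[Proof of Theorem \ref{conv}]
Choose $N\geq1$ such that $\sigma_g=\gamma_{Ng}$ is KK-trivial for all $g$. Let $M=M_A$ be the mapping torus of $\sigma$, and let $\beta$ be the translation action of $\R^d$ on $M$. Since $[0,1]^d$ is compact and $\gamma$ is asymptotically abelian, so is $\beta$. That is, $\|\beta_x(a)b-b\beta_x(a)\|\to0$ as $x\to\infty$, uniformly for $a,b$ in compact subsets of $M$.

The group $G$ acts pointwise on $M$ by $\gamma$. This action commutes with $\beta$ and fixes $Z$. All the constructions below are equivariant for it.

Let $U\subset\R^d$ be an open ball and $q\geq0$. Let $\mathfrak{B}_q(U)\subset C_b([0,\infty)\times\Delta^q,M)$ be the C*-algebra generated by the functions
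\[(t,z)\mapsto\beta_{t\,u(t,z)}(f(t,z)).\]
Here $u$ and $f$ are continuous, $u$ takes values in a compact subset of $U$, and $f$ takes values in a compact subset of $M$. The algebra $\mathfrak{B}_q(U)$ contains $C_0([0,\infty)\times\Delta^q,M)$. It also contains the constant functions with values in $Z$, because the $\beta$-orbits in $Z$ are compact. Put
\[\mathfrak{A}_q(U)=\mathfrak{B}_q(U)/C_0([0,\infty)\times\Delta^q,M).\]
These are simplicial C*-algebras in $q$, and they increase with $U$.

If $U\cap U'=\emptyset$, then compact subsets of $U$ and $U'$ have positive distance. So $\mathfrak{A}_q(U)$ and $\mathfrak{A}_q(U')$ commute in $C_b/C_0$. Thus $U\mapsto\Br_r(\mathfrak{A}_q(U))$ is a bisimplicial $\mathrm{Disc}$-algebra in unital C*-algebras, with operations given by multiplication. Sifted colimits of algebras are computed on the underlying objects. Hence
\[X(U)=|\Br_\bullet(\mathfrak{A}_\bullet(U))|\]
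is a $\mathrm{Disc}$-algebra in $\Ind(\EE)$ with an action of $G$.

To identify $X(U)$, consider the maps
\begin{equation}\label{zig}
\mathfrak{A}_q(U)\longleftarrow\mathfrak{B}_q(U)\xrightarrow{\ t=0\ }C(\Delta^q,M)\longleftarrow M.
\end{equation}
They are unital, $Z$-linear, equivariant, and natural in $q$ and $U$. The first has a contractible kernel, and the last is a homotopy equivalence.

We claim that the middle map is a simplicial homotopy equivalence. For $v\in\R^d$, applying $\beta_{tv}$ at time $t$ gives an isomorphism $\mathfrak{B}_\bullet(U)\to\mathfrak{B}_\bullet(U+v)$ that commutes with evaluation at $t=0$. So we may assume that $0\in U$. The functions that are constant in $t$ then give a section. For a simplicial map $\lambda:\Delta^q\to\Delta^1=[0,1]$, put
\[(h_\lambda\varphi)(t,z)=\varphi(\lambda(z)t,z).\]
This sends the generator given by $(u,f)$ to the generator given by $\lambda(z)u(\lambda(z)t,z)$ and $f(\lambda(z)t,z)$. The former takes values in a compact subset of $U$, since $U$ is convex and contains $0$. So the $h_\lambda$ are endomorphisms of $\mathfrak{B}_q(U)$. They form a simplicial homotopy between the identity and the composite of the evaluation with the section. This proves the claim.

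These properties of \eqref{zig} persist after tensoring with $Z^{\otimes r}$. Realizing first in $q$ and then in $r$, and using Lemma \ref{bar}, we obtain
\[X(U)\simeq|\Br_\bullet(M)|\simeq A.\]
These equivalences are natural in $U$, are $G$-equivariant, and preserve the units. In particular, $X$ is locally constant. By Theorem \ref{disc}, $(A,\gamma)$ is an $\Ed_d$-algebra in $\Ind(\EE)$ with unit $1_A$. The nuclear separable C*-algebras span equivalent symmetric monoidal full subcategories of $\KK$ and $\Ind(\EE)$. So $(A,\gamma)$ is an $\Ed_d$-algebra in $\KK$.
\end{proof}

\section{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{conv} shows that 1 implies 2. If 2 holds, then $(A,\id)$ is an $\Ed_d$-algebra. Theorem \ref{real} gives a unital Kirchberg algebra $B$ with a local action $\gamma$, and a unit preserving $KK^G$-equivalence to $(A,\id)$. In particular, each $\gamma_g$ is KK-trivial. By Theorem \ref{class}, $B\cong A$.
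\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle}]
Suppose that $(A,\alpha)$ is an $\Ed_d$-algebra. The local action given by Theorem \ref{real} is pointwise outer (Sec.~\ref{notation}). By Theorem \ref{class}, it is conjugate to a cocycle perturbation of $\alpha$.

Conversely, a cocycle perturbation $\alpha^u$ is $KK^G$-equivalent to $\alpha$ by a class lifting $KK(\id_A)$. If $\alpha^u$ is asymptotically abelian, we apply Theorem \ref{conv} to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
\emph{Step 1: an asymptotically abelian automorphism $\gamma$ forces (a) or (b).} The formula $a\otimes b\mapsto(a\gamma^k(b))_k$ defines a $*$-homomorphism $A\otimes A\to\prod_kA/\bigoplus_kA$. It induces a biadditive map
\[\mu:K_*(A)\times K_0(A)\to\prod_kK_*(A)\Big/\bigoplus_kK_*(A),\]
and $\mu(x,[1]_0)$ is the constant sequence $x$. If $n[1]_0=0$, it follows that $nx=0$ for all $x$. This is (b).

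Suppose that $[1]_0$ has infinite order and that (a) fails. Then $[1]_0$ is divisible by some $m\geq2$ modulo torsion. So $N[1]_0=Nmy$ for some $N\geq1$ and $y\in K_0(A)$. If $N[1]_0=Nm^jy_j$, then the constant sequence $N[1]_0$ equals
\[\mu(N[1]_0,[1]_0)=m^j\mu(y_j,N[1]_0)=Nm^{j+1}\mu(y_j,y).\]
Looking at a large coordinate, we get $N[1]_0=Nm^{j+1}y_{j+1}$ for some $y_{j+1}$. Hence $N[1]_0$ is divisible by all powers of $m$. This is impossible for an element of infinite order in a finitely generated group.

\emph{Step 2: (a) implies that $A$ is an $\Ed_d$-algebra for all $d$.} By the UCT, the unit $\C\to A$ has a left inverse in $\KK$. So $A\simeq\C\oplus A'$, and the trivial square-zero extension makes it a commutative algebra in $\KK$.

\emph{Step 3: (b) implies that $A$ is an $\Ed_1$-algebra.} For $n=1$ we have $A\simeq0$, so let $n\geq2$. An element of maximal order in a finite abelian group generates a direct summand. Thus $K_*(A)$ is the direct sum of $(\Z/n)[1]_0$ and cyclic groups $\Z/m_j$ in degrees $\epsilon_j\in\{0,1\}$, where $1<m_j$ and $m_j\mid n$. Write $n=p_1\cdots p_r$ as a product of primes. Choose $I_j\subset\{1,\dots,r\}$ with $m_j=\prod_{i\in I_j}p_i$.

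Let $R=\mathbb{S}[u_1,\dots,u_r]$ be the spherical monoid ring of $\mathbb{N}^r$, and put $u_I=\prod_{i\in I}u_i$. Each cofibre $R/u_I$ is the suspension spectrum of a pointed commutative monoid, and it is a commutative algebra over $R/(u_1\cdots u_r)$. So the trivial square-zero extension
\[R'=R/(u_1\cdots u_r)\oplus\bigoplus_j\Sigma^{\epsilon_j}R/u_{I_j}\]
is a commutative $R$-algebra.

The $\Ed_2$-ring $\mathbb{S}[u]$ is obtained from the free $\Ed_2$-ring on $u$ by attaching cells of even dimension \cite[3.11, 3.13]{ABM}. Since $KU$ has no odd homotopy, there are $\Ed_2$-maps $\mathbb{S}[u_i]\to KU$ with $u_i\mapsto p_i$. Multiplying them gives an $\Ed_2$-map $R\to KU$. Base change along an $\Ed_2$-map is monoidal. Hence
\[KU\otimes_RR'\simeq KU/n\oplus\bigoplus_j\Sigma^{\epsilon_j}KU/m_j\]
is an $\Ed_1$-algebra in perfect $KU$-modules, and its unit generates $\pi_0(KU/n)$. There is a fully faithful exact symmetric monoidal functor from perfect $KU$-modules to $\KK$ with $KU\mapsto\C$ (see \cite{Bu,BLP}). By the UCT, it carries this module and its unit to $A$ and $KK(1_A)$.

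\emph{Step 4.} Assertion 2 and the last sentence of the theorem follow from Steps 1--3 and Theorem \ref{main}. The ``if'' part of assertion 1 is contained in Theorem \ref{main}. Suppose that $A$ has an asymptotically abelian action of $\Z^d$. By Step 1, either (a) or (b) holds. In case (a), we use Step 2. In case (b), the group $KK(A,A)$ is finite by the UCT, and Theorem \ref{conv} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cuntz}]
The algebra $\cO_n$ satisfies (a) or (b), so it is an $\Ed_1$-algebra. By the UCT, every automorphism $\alpha$ of $\cO_n$ is KK-trivial. Since $B\Z$ is a circle, $(\cO_n,\alpha)$ is equivalent to $(\cO_n,\id)$ in $\Fun(B\Z,\KK)$ by a map lifting the identity. Thus $(\cO_n,\alpha)$ is an $\Ed_1$-algebra, and Theorem \ref{cocycle} applies.
\end{proof}

\end{document}
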